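\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bks}{\backslash}
\newcommand{\ts}{\times}
\newcommand{\ov}{\overline}
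\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\title{The $p$-adic limits of CM points on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_U$ be a Shimura curve of arbitrary level over a totally real field, and let $v$ be any finite place. We determine all accumulation points of CM points, and all limit measures of their Galois orbits, in the Berkovich analytification of $X_U$ at $v$. This removes the hypothesis of Disegni's equidistribution theorem that the $v$-conductors tend to infinity. The limits are governed by the Hodge--Tate period and the connected component. We prove a power-saving error term, uniform in the conductor and valid for suborbits.

Under Disegni's hypothesis we prove more: the local Galois orbits at $v$ equidistribute at all other places, simultaneously and independently. At the real place of a modular curve, this requires global orbits.
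\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Galois orbits of CM points on a Shimura curve equidistribute for the hyperbolic measure on the complex points. At a finite place $v$ there are many possible limits.

Disegni \cite[Theorem A]{Di} treated sequences of local Galois orbits whose $v$-conductor tends to infinity. He sorted these orbits into finitely many basins, one for each irreducible component $V$ of the special fibre of the canonical model. A sequence then converges in the Berkovich space exactly when it ends up in one basin, and its limit is the Shilov point of $V$. For bounded $v$-conductor the answer is known in two cases over $\Q$. Herrero, Menares and Rivera-Letelier \cite{HMR1,HMR2} found all limit measures on the modular curve of level one. P\'erez-Pi\~na \cite{PP} treated Heegner points of Eichler level at an inert prime dividing the discriminant of the quaternion algebra. The extension of \cite{HMR2} to general curves and levels is proposed in \cite[\S1.3]{Di}.

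We solve the problem for every totally real field, quaternion algebra, level, finite place and sequence of CM points.

\subsection{CM points on Shimura curves and their types}\label{setup}
Let $F$ be a totally real field, with finite ad\`eles $\A_f$, and let $\Gamma=\Gal(\ov F/F)$. Let $D$ be a quaternion algebra over $F$ split at exactly one real place, and let $\Sigma$ be its set of finite ramified places. Put $D_f=D\otimes_F\A_f$ and $G=D_f^\ts$. Fix a compact open subgroup $U\subset G$ and a maximal order $R\subset D_f$ with $U\subset R^\ts$.

Let $X_U/F$ be the compactified Shimura curve of level $U$. The group $G$ acts on the right on the limit $X$ over all levels. The set $\Pi$ of geometric connected components of $X$ is a torsor under $\ov{F_+^\ts}\bks\A_f^\ts\cong\Gamma^{\rm ab}$, and $G$ acts on it through the reduced norm. Here a bar over a subgroup denotes closure. We write $c(z)\in\Pi$ for the component of a point $z$, and $dc$ for the invariant probability measure on $\Pi$.

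\subsubsection*{CM points}
A non-cuspidal point $z\in X(\ov F)$ is a \emph{CM point} if it is fixed by $\psi(E^\ts)$, for a CM quadratic extension $E/F$ and an $F$-embedding $\psi\colon E\to D_f$. Its stabiliser is then $\psi(\ov{E^\ts})$. We use two standard facts, for which see \cite[\S3.1]{YZZ}.
\begin{itemize}
\item[(CM1)] The group $\Gamma_E=\Gal(\ov F/E)$ acts by $\sigma z=z\psi(t_\sigma)$. Up to inversion and conjugation, $\sigma\mapsto t_\sigma$ is the reciprocity map onto $C_E:=\ov{E^\ts}\bks\A_{E,f}^\ts$.
\item[(CM2)] The non-cuspidal fixed points of $\psi(E^\ts)$ form two $\Gamma_E$-orbits, on whose tangent spaces $E^\ts$ acts by conjugate characters. They are exchanged by $\Gamma-\Gamma_E$, and also by any element of $G$ that normalises $\psi(E)$ and induces conjugation on it.
\end{itemize}
Write $\psi^{-1}(R)=\OO_F+\fc\OO_E$, and let $\fd$ be the discriminant of $E/F$. Put $\Delta(z)=\Nm(\fd\fc^2)$. The curve $X_U$ has only finitely many CM points with bounded $\Delta$.

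Fix a finite place $v$, with uniformiser $\varpi\in\OO_v$ and residue cardinality $q$. The \emph{$v$-conductor} of $z$ is $s(z)={\rm ord}_v\,\fc$. Let $\Delta^v(z)$ be the norm of the prime-to-$v$ part of $\fd\fc^2$, so that $\Delta\asymp q^{2s}\Delta^v$. Embed $\ov F$ in the completion $\C_v$ of an algebraic closure of $F_v$. Let $X_U^\an$ be the Berkovich analytification over $\C_v$; it is compact and metrisable.

\subsubsection*{Types}
Let $P/F_v$ be the Severi--Brauer curve of $D_v$, with its right action of $D_v^\ts$. Thus $P=\PP^1$ if $v\notin\Sigma$, and $P(F_v)=\emptyset$ otherwise. Let $\cP\subset P(\C_v)$ be the compact set of points of degree $1$ or $2$ over $F_v$. We call these points \emph{rational} and \emph{quadratic} respectively.

A CM point $z\in X(\ov F)$ has a Hodge--Tate period $\pi(z)\in\cP$, recalled in \S\ref{geom}. It is one of the two fixed points of $\psi(E_v^\ts)$, so it is rational exactly when $v$ splits in $E$. The \emph{type} of $z$ is the class
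\[
\tau(z)=[\pi(z),c(z)]\in Y:=(\cP\ts\Pi)/U .
\]
It depends only on the image of $z$ in $X_U$.

The stabiliser in $D_v^\ts$ of a quadratic point $x$ is $K_x^\ts$, for a quadratic subfield $K_x\subset D_v$. Let $s(x)$ be the conductor exponent of the order $K_x\cap R_v$. Quadratic types are isolated in $Y$, and there are finitely many of each conductor. If $v\in\Sigma$, then $s(x)=0$ and $Y$ is finite. If $v\notin\Sigma$, then $x$ is $R_v^\ts$-equivalent to a point $[1:\varpi^{s(x)}\omega]$ with $\omega$ integral. In that case $Y$ is a countable compact space, whose non-isolated points are the finitely many rational types.

\subsection{The limit measures and the main results}
In \S\ref{geom} we attach to each $y\in Y$ a probability measure $\nu_y$ on $X_U^\an$, with support $\Lambda_y$.
\begin{itemize}
\item If $y=[\lambda,c]$ is rational, then $\nu_y$ is the Dirac mass at a Shilov point $\zeta_y$. This point lies in the connected component $c$, above an irreducible component of the special fibre labelled by $\lambda$.
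\item If $y$ is quadratic, then $\Lambda_y$ is a Cantor set in $X_U(\C_v)$. The measure $\nu_y$ is an image of the Haar measure on $B^1\bks B^1_f$, where $B$ is the totally definite quaternion algebra whose finite invariants differ from those of $D$ exactly at $v$. The superscript $1$ denotes the norm-one group.
\end{itemize}
The sets $\Lambda_y$ are pairwise disjoint. For a CM point $z\in X_U(\ov F)$ and a closed subgroup $H\subset\Gamma$, put
\[
\mu_{z,H}=\frac1{|Hz|}\sum_{z'\in Hz}\delta_{z'},\qquad
\nu_{z,H}=\frac1{|Hz|}\sum_{z'\in Hz}\nu_{\tau(z')}.
\]
Call a function on $X_U^\an$ \emph{piecewise affine} if it is the retraction onto a skeleton followed by a continuous piecewise affine function on that finite graph. Such functions are dense among continuous functions, and they are locally constant on $X_U(\C_v)$.

\begin{theoA}\label{A}
There is an absolute constant $\delta>0$ with the following property. For every piecewise affine function $f$ on $X_U^\an$ there is a constant $C_f$ such that
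\begin{equation}\label{main}
|\mu_{z,H}(f)-\nu_{z,H}(f)|\le C_f\,q^{-s(z)}\min\bigl\{1,\ [\Gamma:H]\,\Delta^v(z)^{-\delta}\bigr\}
\end{equation}
for all CM points $z\in X_U(\ov F)$ and all closed subgroups $H\subset\Gamma$.
\end{theoA}

For $H=\Gamma$ the error is at most a constant times a negative power of $\Delta(z)$. For trivial $H$ it is $O(q^{-s(z)})$. The latter rate is optimal, as the quasicanonical liftings of an ordinary elliptic curve show.

To list the limits, let $E/F$ be a CM extension in which no place of $\Sigma$ splits. The group $\Gamma_E$ has two orbits $\Pi_E^\pm$ on $\Pi$. If $v$ splits in $E$, an \emph{$E$-pair} is any $(x,x')\in P(F_v)^2$. Otherwise an $E$-pair is $(x,x')$ with $x\in P(E_v)$ and $x'$ its conjugate. In both cases we allow $x=x'$.

\begin{theoA}\label{B}
Let $(z_n)$ be a sequence of pairwise distinct CM points of $X_U(\ov F)$.
\begin{enumerate}
\item The sequence converges in $X_U^\an$ if and only if one of the following holds:
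\begin{itemize}
\item $\tau(z_n)$ tends to a rational type $y$, in which case $z_n\to\zeta_y$;
\item $\tau(z_n)$ is eventually equal to a quadratic type $y$, and $(z_n)$ is Cauchy in $\Lambda_y$.
\end{itemize}
The set of accumulation points of the set of all CM points is $\bigsqcup_{y\in Y}\Lambda_y$.

\item Let $H_n\subset\Gamma$ be closed subgroups such that the right-hand side of \eqref{main} tends to $0$, for instance $H_n=\Gamma$. Then $\mu_{z_n,H_n}$ converges if and only if $\tau_*\mu_{z_n,H_n}$ converges to a measure $m$ on $Y$. The limit is then $\sum_y m(\{y\})\,\nu_y$.

\item As $(z_n)$ varies, the limits of $\mu_{z_n,\Gamma}$ are exactly the measures
\begin{equation}\label{lim1}
\int_{\Pi_E^+}\nu_{[x,c]}\,dc+\int_{\Pi_E^-}\nu_{[x',c]}\,dc ,
\end{equation}
with $E$ as above and $(x,x')$ an $E$-pair. For all $E$ outside a finite set depending on $U$ and $v$, this measure equals
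\begin{equation}\label{lim2}
\frac12\int_\Pi(\nu_{[x,c]}+\nu_{[x',c]})\,dc .
\end{equation}
\end{enumerate}
\end{theoA}

If $s(z_n)\to\infty$, all limits of $\tau(z_n)$ are rational. Projecting part (1) to the Berkovich space over $F_v$ then gives Disegni's theorem, with basins described as neighbourhoods of rational types. For the modular curve of level one, the exceptional fields in part (3) are unramified outside $v$, and they account for the symmetry breaking found in \cite[Theorem B]{HMR2}.

Our last result keeps Disegni's hypothesis and strengthens his conclusion. For each place $w$ of $F$, embed $\ov F$ in $\C_w$, and let $X_{U,w}^\an$ be the corresponding Berkovich space or Riemann surface. For finite $w$, let $\nu^w_z$ be the measure attached to the type of $z$ at $w$. For real $w$, let $\nu_z^w$ be the hyperbolic probability measure on the component of $z$.

\begin{theoA}\label{C}
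Let $(z_n)$ be CM points of $X_U(\ov F)$ whose $v$-conductor tends to infinity. Let $H_n\subset\Gamma$ be closed subgroups containing the inertia group at $v$. Then
\[
\frac1{|H_nz_n|}\sum_{z\in H_nz_n}\Bigl(\delta_z-\bigotimes_w\nu_z^w\Bigr)\longrightarrow0
\]
weakly on $\prod_wX_{U,w}^\an$, where $w$ runs over all places of $F$ and $z$ is embedded diagonally. If $D=M_2(\Q)$, we either omit the real place or assume that $H_n=\Gamma$.
\end{theoA}

The CM fields may vary, and no splitting condition is imposed. The hypothesis on the conductor is needed for inertia orbits, whose size is otherwise bounded. For full orbits, the statement without that hypothesis is a form of the simultaneous equidistribution conjecture of Michel and Venkatesh, which we do not prove.

\subsection{Method, related work, and organisation of the paper}
In \S\ref{geom} we construct the measures $\nu_y$ and show that they depend continuously on $y$. The main observation is that a CM point, viewed over the maximal unramified extension of $F_v$, is fixed by the units of a torus. As the conductor grows, the torus degenerates to a unipotent group, and this identifies the limiting Shilov point. The argument replaces the intersection computations of \cite{Di}. Like \cite{Di} and \cite{HMR1}, we use Gross's quasicanonical liftings to see that the limit is a Shilov point in the first place. For modular curves, the description of the fibres of $\pi$ as quaternionic coset spaces appears in Howe's work \cite{Ho}.

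In \S\ref{periods} we prove Theorems \ref{A} and \ref{B}. At a nonsplit place the error term is a toric period on $B^\ts$. The automorphic forms involved turn out to lie in one finite-dimensional space, whatever the conductor. We bound their periods by Waldspurger's formula and subconvexity, following Michel \cite{Mi}, Clozel--Ullmo \cite{CU} and Zhang \cite{Zh}. We do not optimise $\delta$; see \cite{HY} for explicit subconvex exponents. The constant $C_f$ is ineffective, because we use Siegel's theorem.

Theorem \ref{C} is proved in \S\ref{several}, from the same degeneration of tori and a consequence of Ratner's theorem given in the Appendix. The use of Ratner's theorems for CM points is due to Vatsal and Cornut; see \cite{CV}, which treats simultaneous reductions within one isogeny class.

Equidistribution in the special fibres of Shimura curves is studied by Saettone \cite{Sa}. For simultaneous equidistribution of full orbits over $\Q$, see \cite{ALMW}, which assumes two fixed split primes, and \cite{BBR}, which assumes many small split primes.

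\section{Geometry of the limit sets}\label{geom}

\subsection{Quadratic types}\label{quad}
Let $B$ be as in the introduction, and identify $B_f$ with $D_f$ away from $v$. For compact open $U_v\subset D_v^\ts$, let $M_{U_v}$ be the Lubin--Tate space (if $v\notin\Sigma$) or the Drinfeld space (if $v\in\Sigma$) of level $U_v$ over $\C_v$. Quasi-isogenies of all heights are allowed. The set $M=\varprojlim M_{U_v}(\C_v)$ carries commuting continuous actions of $B_v^\ts$ on the left and $D_v^\ts$ on the right, which agree on $F_v^\ts$. We use the following results.
\begin{itemize}
\item[(U1)] The quotient $B^\ts\bks(M_{U_v}\ts G^v/U^v)$ is the supersingular locus of $X^\an_{U_vU^v}$ if $v\notin\Sigma$ \cite[\S\S7.4, 11]{Ca}. It is the whole curve if $v\in\Sigma$ (\v Cerednik--Drinfeld; see \cite{Va,BZ}). These identifications are compatible with the action of $G$.
\item[(U2)] The Hodge--Tate period map $\pi\colon M\to P(\C_v)-P(F_v)$ is surjective and $D_v^\ts$-equivariant, and $B_v^\ts$ acts simply transitively on its fibres. If $x=\pi(m)$ is quadratic, there is an $F_v$-algebra embedding $\kappa\colon K_x\to B_v$ with $mt=\kappa(t)m$ for all $t\in K_x^\ts$. This is the duality between the two towers; see \cite{FGL} and \cite[Theorems B and E]{SW}.
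\end{itemize}

By (U1) there is a $G$-equivariant map $\rho\colon M\ts G^v\to X(\C_v)$. Its image $X^{\rm ss}$ contains every CM point whose field is nonsplit at $v$. Two pairs have the same image if and only if, for every level $U'$, they are related by elements of $B^\ts$ and $U'$. Hence $\pi$ descends to a $G$-equivariant map on $X^{\rm ss}$.

For quadratic $x$, let $\Lambda_x\subset X^{\rm ss}$ be the fibre of $\pi$ over $x$. Choose $m_x\in M$ of period $x$, and put
\[
\rho_x(b)=\rho(b_vm_x,b^v)\quad(b\in B_f^\ts),\qquad Z=\ov{B^\ts}\bks B_f^\ts .
\]
The space $Z$ is compact. Since $B$ is totally definite, $B^\ts/F^\ts$ is discrete in $B_f^\ts/\A_f^\ts$, and so $\ov{B^\ts}=B^\ts\ov{F^\ts}$.

\begin{lemm}\label{fibre}
Let $x$ be quadratic.
\begin{enumerate}
\item The map $\rho_x$ induces a homeomorphism $Z\to\Lambda_x$.
\item The fibres of $c\circ\rho_x\colon Z\to\Pi$ are the $B_f^1$-orbits.
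\item If $z=\rho_x(b)$ has CM by $(E,\psi)$, there is an embedding $\iota\colon E\to B$ such that $z\psi(t)=\rho_x(\iota(t)b)$ for all $t\in\A_{E,f}^\ts$. Away from $v$ we have $b^{-1}\iota b=\psi$.
\item CM points are dense in $\Lambda_x$, and the image of $\Lambda_x$ in $X_U(\C_v)$ has no isolated points.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The map $\rho_x$ is continuous, left $B^\ts$-invariant and onto $\Lambda_x$. Suppose that $\rho_x(b')=\rho_x(b)$. For each level $U'$ there are $\beta\in B^\ts$ and $k\in U'$ with
\[
(b'_vm_x,b'^v)=\beta\,(b_vm_xk_v,b^vk^v).
\]
Comparing periods gives $k_v\in K_x^\ts$, and then (U2) gives $b'=\beta b\,(\kappa(k_v),k^v)$. Shrinking $U'$, we get $b'\in\ov{B^\ts}b$.

(2) The continuous map $b\mapsto c(\rho_x(b))\nrd(b)^{-1}$ is left $B^\ts$-invariant and right $G^v$-invariant. By weak approximation $B^\ts G^v$ is dense in $B_f^\ts$, so this map is constant. It remains to note that $\nrd(\ov{B^\ts})=\ov{F_+^\ts}$. This holds because $\nrd B^\ts=F_+^\ts$ and the squares have finite index in $\OO_F^\ts$.

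(3) The point $x$ is fixed by $\psi(E^\ts)$, so $K_x=\psi(E_v)$. Put $\iota=b\,(\kappa\circ\psi_v,\psi^v)\,b^{-1}\colon\A_{E,f}\to B_f$. The stated identity holds by (U2), and we must show that $\iota(E)\subset B$. For $t\in E^\ts$, part (1) gives $\iota(t)=\beta a$ with $\beta\in B^\ts$ and $a\in\A_f^\ts$. If ${\rm tr}(t)\ne0$, taking traces shows that $a\in F^\ts$. Such elements $t$ span $E$.

(4) Choose a CM field $E$ that is nonsplit at $\Sigma$ and has $E_v\cong K_x$. By Skolem--Noether, any point with CM by $E$ has a $D_v^\ts$-translate in $\Lambda_x$. The $G^v$-orbit of that translate is dense in $\Lambda_x$, again by weak approximation.

By (1), the fibre through $b$ of $B_f^\ts\to X_U(\C_v)$ is contained in $B^\ts b\,(\kappa(K_x^\ts)\ts G^v)$. This is a countable union of nowhere dense sets, so no fibre is open.
\end{proof}

Let $\Lambda_{x,c}\subset\Lambda_x$ be the fibre over $c\in\Pi$. Let $\nu_{x,c}$ be its $B_f^1$-invariant probability measure. Changing $m_x$ changes $\rho_x$ by a right translation, which normalises $B_f^1$. So $\nu_{x,c}$ is independent of $m_x$, and $(x,c)\mapsto\nu_{x,c}$ is $G$-equivariant.

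For $y=[x,c]$, define $\Lambda_y$ and $\nu_y$ as the images of $\Lambda_{x,c}$ and $\nu_{x,c}$ in $X_U^\an$. The sets $\Lambda_y$ are disjoint, because $(\pi,c)$ is $U$-equivariant. The image of $\Lambda_x$ is a finite union of them. Hence each $\Lambda_y$ is a Cantor set in which CM points are dense.

\subsection{Rational types}\label{rat}
For the rest of this section we assume that $v\notin\Sigma$, and identify $R_v$ with $M_2(\OO_v)$. Let $\breve F$ be the completed maximal unramified extension of $F_v$, with ring of integers $\breve\OO$.

Call a level \emph{good} if it is a normal subgroup $U_mU^v$ of $R^\ts$, where $U_m=1+\varpi^mR_v$ with $m\ge1$, and $U^v$ is sufficiently small in terms of $m$. Suppose that $U$ is good, and let $\pr\colon X_U\to X_0:=X_{R_v^\ts U^v}$ be the projection. Put $\phi_m=|(\OO_v/\varpi^m)^\ts|$. We recall the integral models over $\breve\OO$ from \cite[\S\S7--9]{Ca} and \cite[Ch.~13]{KM}.

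The model of $X_0$ is smooth. The model of $X_U$ is regular, and finite flat over it. The generic fibre of each of its connected components splits into $\phi_m$ geometric components. The special fibre of each is a union of irreducible curves $V(\lambda)$, for $\lambda\in\PP^1(\OO_v/\varpi^m)$, which meet only at supersingular points. Each $V(\lambda)$ has multiplicity $\phi_m$: a uniformiser at its generic point is given by a point of exact order $\varpi^m$ on a formal module of height one.

For $z\in X(\C_v)$ with ordinary reduction, the period $\pi(z)\in\PP^1(F_v)$ is the line in the Tate module given by the connected part. It is $G$-equivariant, and $z$ reduces to a point of $V(\pi(z))$.

Each component of $X_0^\an$ has a \emph{Gauss point}, which reduces to the generic point of its special fibre. Let $\cS\subset X_U^\an$ be the preimage of the set of Gauss points.

\begin{lemm}\label{shilov}
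The set $\cS$ consists of one point $\zeta_{[\lambda,c]}$ for each rational type. It is the unique point in the component $c$ that reduces to the generic point of a curve $V(\lambda)$.
\end{lemm}

\begin{proof}
The points of $\cS$ are those that reduce to generic points. Over $\breve F$, there is exactly one such point for each $V(\lambda)$ \cite[Proposition 2.4.4]{Be}. Its completed residue field has ramification index $\phi_m$ over $\breve F$. The number of points above it in $X_U^\an$ is the degree of the algebraic closure of $\breve F$ in that field. This extension is totally ramified, so the number is at most $\phi_m$. By Galois symmetry, each of the $\phi_m$ geometric components contains at least one of these points.
\end{proof}

This labelling is compatible with $R^\ts$ and with change of level. For an arbitrary level $U$, define $\zeta_y$ as the image of the corresponding point at a good level $U'\subset U$. The fibres of $X_{U'}^\an\to X_U^\an$ are $U$-orbits, so distinct types give distinct points. Put $\Lambda_y=\{\zeta_y\}$ and $\nu_y=\delta_{\zeta_y}$.

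\subsection{Convergence to Shilov points}
Let $U$ be good. The complement of the Gauss points in $X_0^\an$ is the disjoint union of the residue discs $\mathbf D_a$. Choose a coordinate $t_a$ on each disc, defined over $\breve\OO$ and centred at the canonical lifting when $a$ is ordinary. On $\pr^{-1}(\mathbf D_a)$ put
\[
r=-\log_q|t_a\circ\pr|,\qquad\text{where } |\varpi|=q^{-1}.
\]
Points of $X_0$ that are CM, or that come from a point with quadratic period, are quasicanonical liftings, of level equal to their conductor. The theory of these liftings \cite{Gr,Me} gives the following.
\begin{itemize}
\item[(Q)] At such a point of conductor $s\ge1$, the number $1/r$ equals $q^{s-1}(q-1)$, $q^{s-1}(q+1)$ or $2q^s$, in the split, inert and ramified cases respectively. In particular $0<r\le2q^{-s}$. An ordinary residue disc contains at most $q^s$ CM points of conductor $s$, for every $s\geq 0$.
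\end{itemize}

\begin{lemm}\label{annuli}
Let $f$ be piecewise affine. There are a finite set $A$ of residue discs, containing the supersingular ones, and a number $\eps\in(0,1)$ with the following properties.
\begin{enumerate}
\item For $a\notin A$, the function $f$ is constant on the closure of each connected component of $\pr^{-1}(\mathbf D_a)$.
\item For $a\in A$, the subset $\{0<r<\eps\}$ of $\pr^{-1}(\mathbf D_a)$ is a finite disjoint union of open annuli $W$. The closure of each $W$ contains exactly one point $\zeta_W\in\cS$, and $f=f(\zeta_W)+\alpha_Wr$ on $W$ for a constant $\alpha_W$.
\end{enumerate}
\end{lemm}

\begin{proof}
By simultaneous semistable reduction \cite[Theorem A]{ABBR}, there are arbitrarily large skeleta $T$ of $X_0^\an$ such that $\pr^{-1}(T)$ is a skeleton. The map $\pr$ then commutes with the retractions and is affine on edges. Take $T$ so large that it contains the Gauss points and meets every supersingular disc, and that $f$ factors through $\pr^{-1}(T)$.

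Let $A$ be the set of discs meeting $T$. Then (1) holds. For small $\eps$, the set in (2) is the preimage under retraction of finitely many open segments. Each of these issues from a point of $\cS$, and both $f$ and $r$ are affine on it.
\end{proof}

\begin{prop}\label{ordinary}
Let $f$ be piecewise affine, and let $z$ be a CM point whose field is split at $v$. Then $|f(z)-f(\zeta_{\tau(z)})|\ll_fq^{-s(z)}$. The difference vanishes unless $\pr(z)$ lies in a disc of $A$.
\end{prop}

\begin{proof}
Let $\Omega$ be the connected component of $\pr^{-1}(\mathbf D_a)$ that contains $z$. Its boundary is a nonempty subset of $\cS$. Under the reduction map, preimages of closed sets are open. So $\Omega$ reduces to a single ordinary point, which lies on $V(\pi(z))$ and on no other irreducible component.

Let $\zeta_{[\lambda,c]}$ be a boundary point of $\Omega$. It lies in the connected component of $z$. The preimage of $V(\lambda)$ is an open neighbourhood of it, and therefore meets $\Omega$. Hence $[\lambda,c]=\tau(z)$. Now apply Lemma \ref{annuli} and (Q); for bounded $s(z)$ the estimate is trivial.
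\end{proof}

\begin{prop}\label{degen}
Let $z_n\in X^{\rm ss}$ have quadratic periods, and suppose that $(\pi(z_n),c(z_n))\to(\lambda,c)$ with $\lambda$ rational. Then $z_n\to\zeta_{[\lambda,c]}$ at every level.
\end{prop}

\begin{proof}
By Lemma \ref{fibre}(4) we may assume that $z_n$ is a CM point, say for $(E_n,\psi_n)$. The conductors tend to infinity. By (Q), the accumulation points of $(z_n)$ at any good level lie in the finite set $\cS$. By a diagonal argument, every subsequence has a further subsequence that converges to $\zeta_{[\lambda',c]}$ at all levels, for some $\lambda'\in\PP^1(F_v)$. We must show that $\lambda'=\lambda$.

Choose $e_n\in\psi_n(E_{n,v})$ of trace zero with $e_n\in R_v-\varpi R_v$. Passing to a subsequence, we may assume that $e_n\to e\ne0$. The eigenlines of $e_n$ are $\pi(z_n)$ and its conjugate, and both tend to $\lambda$. So $e$ is nilpotent, and $\lambda$ is the only fixed point of $g=1+\varpi e$.

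The element $t_n=1+\varpi e_n$ is a unit of $\psi_n(E_{n,v})$. By (CM1) and class field theory, $z_nt_n$ is conjugate to $z_n$ under the inertia group at $v$. At a good level $U_mU^v$ we have $z_nt_n=z_ng$ for large $n$. Thus $z_n$ and $z_ng$ have the same image in the Berkovich space over $\breve F$. The same is then true of their limits $\zeta_{[\lambda',c]}$ and $\zeta_{[\lambda'g,c]}$. Taking reductions gives $\lambda'g\equiv\lambda'\pmod{\varpi^m}$. Since $m$ is arbitrary, $g$ fixes $\lambda'$, and so $\lambda'=\lambda$.
\end{proof}

\begin{coro}\label{cont}
\begin{enumerate}
\item At any level, the map $y\mapsto\nu_y$ is continuous.
\item In the setting of Lemma \ref{annuli}, there is $s_0\ge m$ with the following property. If $z\in\Lambda_x$ and $s(x)\ge s_0$, then the image of $z$ lies in an annulus $W$ with $\zeta_W=\zeta_{[\lambda,c(z)]}$, where $\lambda$ is any rational point congruent to $x$ modulo $\varpi^m$.
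\end{enumerate}
\end{coro}

\begin{proof}
Part (1) follows from the proposition, since quadratic types are isolated.

For (2), note first that by (Q) the point $z$ lies in some $W$ once $s(x)$ is large. If (2) failed, there would be counterexamples $z_n$ in a single $W$, with conductors tending to infinity and with $(\pi(z_n),c(z_n))$ convergent. Then $r(z_n)\to0$, so $z_n\to\zeta_W$. This contradicts the proposition.
\end{proof}

\section{Toric periods}\label{periods}
In this section $v$ is again an arbitrary finite place. Fix a maximal order $R'\subset B_f$ that equals $R$ away from $v$.

\subsection{A bound for periods}
Call a function on $Z$ \emph{balanced} if it is locally constant and has mean zero on every $B_f^1$-orbit.

\begin{prop}\label{toric}
There is an absolute constant $\delta\in(0,1/3]$ with the following property. Let $\varphi$ be balanced. Let $\iota\colon E\to B$ be an embedding of a CM extension, let $b\in B_f^\ts$, and let $\chi$ be a character of $C_E$. Let $\fc'$ be the conductor of $\iota^{-1}(bR'b^{-1})$, and put $\Delta'=\Nm(\fd\fc'^2)$. Then, for the probability Haar measure on $C_E$,
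\[
I:=\int_{C_E}\varphi(\iota(t)b)\chi(t)\,dt\ \ll_\varphi\ \Delta'^{-\delta}.
\]
\end{prop}

\begin{proof}
Since $\varphi$ is balanced, it is a finite sum of pure tensors in infinite-dimensional automorphic representations of $B^\ts$ that are trivial at infinity. So we may assume that $\varphi=\otimes\varphi_u$ lies in one such representation $\xi$, with each $\varphi_u$ a unit vector. The Jacquet--Langlands transfer of $\xi$ is cuspidal and holomorphic of parallel weight $2$. It is tempered at all finite places \cite{Bl}.

Choose an ideal $\fn$, divisible by the discriminant of $B$, such that $\varphi$ is invariant under $R'^\ts\cap(1+\fn R')$. We may assume that $I\ne0$. Then $\chi$ is inverse to the central character of $\xi$ on $\A_f^\ts$, and the conductor of $\chi$ divides $\fn\fc'\OO_E$.

Let $\eta$ be the quadratic character of $E/F$. Waldspurger's formula (\cite{Wa}, \cite[Theorem 1.4]{YZZ}) gives
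\begin{equation}\label{wald}
|I|^2\ll_\varphi\frac{|L(1/2,\xi\ts\chi)|}{L(1,\eta)^2\,\Nm\fd^{1/2}}\prod_{u\nmid\infty}|I_u|,
\end{equation}
where
\[
I_u=\frac{L(1,\eta_u)L(1,\xi_u,{\rm ad})}{\zeta_{F_u}(2)L(1/2,\xi_u\ts\chi_u)}
\int_{E_u^\ts/F_u^\ts}\langle\xi_u(b_u^{-1}\iota(t)b_u)\varphi_u,\varphi_u\rangle\,\chi_u(t)\,dt .
\]
Here $\OO_{E_u}^\ts/\OO_u^\ts$ has volume $1$; this normalisation produces the factor $\Nm\fd^{-1/2}$. We have $I_u=1$ for $u\nmid\fn\fd\fc'$. By temperedness, the quotient of local $L$-factors is bounded by an absolute constant. In particular $I_u\ll1$ if $B_u$ is a division algebra.

Suppose that $B_u$ is split. Let $q_u$ be the residue cardinality and put $s={\rm ord}_u\,\fc'$. Let $o$ be the vertex $b_uR'_ub_u^{-1}$ of the Bruhat--Tits tree, and let $\ell(t)$ be the distance from $o$ to $\iota(t)o$. By temperedness \cite{CHH}, the integrand is $\ll_\varphi(1+\ell(t))q_u^{-\ell(t)/2}$.

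The maximal orders containing $\iota(\OO_{E_u})$ form a vertex, an edge or a line, at distance $s$ from $o$. A unit $t$ has $\ell(t)=2k$, where $k\in[0,s]$ is minimal such that $t$ lies in the order of conductor exponent $s-k$. These units have measure at most $2q_u^{k-s}$. Each nontrivial coset of $F_u^\ts\OO_{E_u}^\ts$ moves the projection of $o$ to the edge or line by some $j\ge1$. On that coset $\ell(t)=2s+j$, and at most two cosets give the same $j$. Hence
\[
I_u\ll_\varphi\sum_{k=0}^sq_u^{k-s}(1+2k)q_u^{-k}+\sum_{j\ge1}(1+2s+j)q_u^{-s-j/2}\ll(1+s)^2q_u^{-s}.
\]
By the divisor bound, $\prod_u|I_u|\ll_{\varphi,\epsilon}\Delta'^\epsilon/\Nm\fc'$ for every $\epsilon>0$.

The automorphic induction of $\chi$ has fixed archimedean type, and its conductor divides $\fd\fn^2\fc'^2$. The subconvex bound of Michel and Venkatesh \cite[Theorems 1.1 and 1.2]{MV} therefore gives $L(1/2,\xi\ts\chi)\ll_\varphi\Delta'^{1/2-\delta_0}$, with an absolute $\delta_0\in(0,1/2)$. By the Brauer--Siegel theorem, $L(1,\eta)\gg_\epsilon\Nm\fd^{-\epsilon}$. Thus \eqref{wald} gives $|I|^2\ll\Delta'^{-\delta_0+3\epsilon}$, and we may take $\delta=\delta_0/3$.
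\end{proof}

\subsection{Uniformity in the conductor}
Assume that $U=U_vU^v$, and that $U$ is good if $v\notin\Sigma$. Fix a piecewise affine function $f$. For quadratic $x$, put
\[
\varphi_x(b)=f(\rho_x(b))-\nu_{[x,c(\rho_x(b))]}(f).
\]
This function is balanced, by Lemma \ref{fibre} and because $f$ is locally constant on $X_U(\C_v)$.

\begin{lemm}\label{uniform}
For suitable choices of the points $m_x$, all the functions $\varphi_x$ are right-invariant under one compact open subgroup of $B_f^\ts$. Moreover $\|\varphi_x\|_\infty\ll_fq^{-s(x)}$.
\end{lemm}

\begin{proof}
The points $x$ of bounded conductor form finitely many $U_v$-orbits. Within each orbit, choose the points $m_x$ to be $U_v$-translates of one another. This produces only finitely many functions $\varphi_x$. So we may assume that $v\notin\Sigma$ and $s(x)\ge s_0$.

Let $W(b)$ be the annulus containing the image of $\rho_x(b)$. By Lemma \ref{annuli}, Corollary \ref{cont}(2) and (Q),
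\[
f(\rho_x(b))=f(\zeta_{[\lambda,c(\rho_x(b))]})+r_x\,\alpha_{W(b)},
\]
where $\lambda$ and $r_x\le2q^{-s(x)}$ depend only on $x$. The first term is constant on $B_f^1$-orbits. Therefore $\varphi_x(b)$ is $r_x$ times the difference between $\alpha_{W(b)}$ and its mean over the $B_f^1$-orbit of $b$. This proves the bound on $\|\varphi_x\|_\infty$.

The function $W(b)$ is right $U^v$-invariant. It remains to find an open subgroup of $B_v^\ts$, independent of $x$, under which it is right-invariant.

The space $M_{R_v^\ts}$ is a disjoint union of discs over $\breve\OO$, indexed by the height. For each $b^v$, the uniformisation maps each of them isomorphically over $\breve\OO$ onto a residue disc. Since $\eps<1$, the annulus $\{0<r<\eps\}$ in such a disc does not depend on the $\breve\OO$-coordinate. Hence the preimage $\cW\subset M_{U_v}$ of all these annuli is stable under $B_v^\ts$.

The space $\cW$ has finitely many connected components of each height. The group $R_v'^\ts$ preserves heights and commutes with $\varpi$, which shifts them by $\pm2$. So the kernel $J$ of the action of $R_v'^\ts$ on $\pi_0(\cW)$ has finite index. It contains all $n$th powers for some $n\geq1$, and is therefore open. It is normal in $B_v^\ts$, because $R_v'^\ts$ is normal in the unit group of the division algebra $B_v$.

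For $k\in J$, the points $b_vm_x$ and $b_vkm_x=(b_vkb_v^{-1})b_vm_x$ thus lie in the same component of $\cW$. Hence $W(bk)=W(b)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{A}]
The measures are compatible with change of level, and piecewise affine functions pull back to piecewise affine functions. So we may assume that $U$ is as in the previous subsection. The quantity to be bounded is the mean over $Hz$ of
\[
f^\circ(z'):=f(z')-\nu_{\tau(z')}(f).
\]
Put $s=s(z)$. By Proposition \ref{ordinary} and Lemma \ref{uniform}, we have $f^\circ\ll_fq^{-s}$ on $Hz$. This proves the first of the two bounds in \eqref{main}. For the second we may assume that $[\Gamma:H]$ is finite.

\emph{Suppose that $v$ splits in $E$.} By Proposition \ref{ordinary} and (Q), the function $f^\circ$ vanishes at all but $O_f(q^s)$ points of $Hz$. Its mean is therefore $O_f(1/|Hz|)$. By (CM1), the class number formula for orders, and the Brauer--Siegel theorem,
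\[
[\Gamma:H]\,|Hz|\ \ge\ |\Gamma_Ez|\ \ge\ |\Pic(\OO_F+\fc\OO_E)|\ \gg_F\ q^s\,\Delta^v(z)^{1/3}.
\]
This gives \eqref{main}, since $\delta\le1/3$.

\emph{Suppose that $v$ does not split in $E$.} The set $Hz$ is a union of at most two orbits of $H\cap\Gamma_E$, and it suffices to treat one of them. Lift a point of that orbit to $\rho_x(b)\in X(\C_v)$. Let $H'\subset C_E$ be the image of $H\cap\Gamma_E$; its index is at most $[\Gamma:H]$. By (CM1) and Lemma \ref{fibre}(3), the mean of $f^\circ$ over the orbit is
\[
\sum_{\chi|_{H'}=1}\ \int_{C_E}\varphi_x(\iota(t)b)\chi(t)\,dt .
\]
By Lemma \ref{uniform}, the function $q^s\varphi_x$ lies in a bounded subset of a fixed finite-dimensional space of balanced functions. Apply Proposition \ref{toric} to a basis of this space. The ideals $\fc'$ and $\fc$ agree away from $v$, so $\Delta'\ge\Delta^v(z)$. Each of the at most $[\Gamma:H]$ terms is therefore $O_f(q^{-s}\Delta^v(z)^{-\delta})$.
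\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(1) We claim that if $\tau(z_n)\to y$, then all limit points of $(z_n)$ lie in $\Lambda_y$.

If $y$ is quadratic, then eventually $\tau(z_n)=y$, and $z_n$ lies in the compact set $\Lambda_y$. If $y$ is rational, choose lifts to $X$ for which $(\pi(z_n),c(z_n))$ converges, and work at a good level. The terms whose field is nonsplit at $v$ tend to $\zeta_y$ by Proposition \ref{degen}. The other terms eventually have type $y$. They tend to $\zeta_y$ by Proposition \ref{ordinary}, because only finitely many of them of each conductor lie above $A$. This proves the claim.

The space $Y$ is compact and the sets $\Lambda_y$ are disjoint. So the claim shows that $\tau(z_n)$ converges whenever $(z_n)$ does, and the criterion follows. The claim also shows that all accumulation points of CM points lie in $\bigsqcup\Lambda_y$. Conversely, every point of this set is an accumulation point, by Lemma \ref{fibre}(4) and Proposition \ref{degen}.

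(2) The map $m\mapsto\sum_ym(\{y\})\nu_y$ is continuous on the compact space of probability measures on $Y$. This follows from Corollary \ref{cont}(1), or from the finiteness of $Y$ when $v\in\Sigma$. The map is injective, because $m(\{y\})$ is the mass of $\Lambda_y$. It is therefore a homeomorphism onto a closed set. It sends $\tau_*\mu_{z,H}$ to $\nu_{z,H}$, and $\mu_{z_n,H_n}-\nu_{z_n,H_n}\to0$ by Theorem \ref{A}.

(3) Let $z\in X(\ov F)$ have CM by $(E,\psi)$. Put $x=\pi(z)$, and let $x'$ be the other fixed point of $\psi(E_v^\ts)$. Name the two orbits so that $c(z)\in\Pi_E^+$. By (CM1) and (CM2), the conjugates of $z$ above $\Pi_E^+$ have period $x$, and those above $\Pi_E^-$ have period $x'$. So $\nu_{z,\Gamma}$ is the measure \eqref{lim1}.

If the quadratic character $\eta$ of $E/F$ is nontrivial on $\nrd(U\cap G^v)$, then some element of $U$ fixes $x$ and $x'$ and exchanges $\Pi_E^\pm$. In that case \eqref{lim1} equals \eqref{lim2}. The remaining fields $E$ are unramified outside a fixed finite set of places, so they are finite in number.

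There are finitely many possibilities for $E_v$, and the set of $E$-pairs is compact. By continuity of $y\mapsto\nu_y$, the measures \eqref{lim1} therefore form a closed set. By Theorem \ref{A}, this set contains every limit of $\mu_{z_n,\Gamma}$.

Conversely, let $(x,x')$ be an $E$-pair with $x\ne x'$. The group $D_v^\ts$ acts transitively on such pairs, so $(x,x')$ comes from a point $z$ with CM by $E$. Translation by $G^v$ does not change the pair. We first translate so that $c(z)\in\Pi_E^+$. We then translate by elements of $\SL_2(F_u)$, at a finite place $u\notin\Sigma\cup\{v\}$, so that the conductor at $u$ tends to infinity. Along the resulting sequence $\nu_{z_n,\Gamma}$ is constantly equal to \eqref{lim1}, so this measure is a limit. An $E$-pair with $x=x'$ is a limit of pairs with $x\ne x'$, and is reached by a diagonal argument.
\end{proof}

\section{Several places}\label{several}
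For each place $w$, let $B(w)$ be the quaternion algebra whose ramification set is the symmetric difference of $\{w\}$ and $\Sigma\cup\{\text{real places}\}$. These algebras are pairwise non-isomorphic. For finite $w$, the algebra $B(w)$ is the one used in \S\ref{quad}. For real $w$, the non-cuspidal points of $X_{U,w}^\an$ form the space $B(w)^\ts\bks(\C-\mathbf R)\ts G/U$, compatibly with the action of $G$ (\cite{DN}, \cite[\S3.1]{YZZ}). We write $[B^1]$ for the quotient of the group of all adelic points of $B^1$ by its rational points.

\begin{proof}[Proof of Theorem \ref{C}]
The hypothesis implies that $v\notin\Sigma$. It suffices to test against a product $\prod_{w\in S}f_w$ of continuous functions, where $S$ is a finite set of places. We may pass to subsequences freely. Lift $z_n$ to a point of $X$ with CM by $(E_n,\psi_n)$. Splitting each orbit in two if necessary, we may replace $H_n$ by $H_n\cap\Gamma_{E_n}$. Then the period $\pi_w$ at each finite place $w$ is constant on $H_nz_n$.

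\emph{Step 1: places with rational limit.} We may assume that $\pi_w(z_n)$ has a limit $x_w$ for each finite $w\in S$. Let $S_0$ be the set of finite $w\in S$ for which $x_w$ is rational, and put $S_1=S-S_0$. Then $v\notin S_1$.

Let $w\in S_0$. Since $\Delta(z_n)\to\infty$, we may apply Theorem \ref{B}(1) and Corollary \ref{cont}(1) at $w$. They show that both $f_w(z)$ and $\nu_z^w(f_w)$ equal $f_w(\zeta_{[x_w,c(z)]})+o(1)$, uniformly for $z\in H_nz_n$. So the places of $S_0$ contribute the same locally constant function of $c(z)$ to both sides.

\emph{Step 2: the remaining places.} Let $w\in S_1$ be finite. Translating $z_n$ by elements of $D_w^\ts$ that tend to $1$, we may assume that $\pi_w(z_n)=x_w$. For large $n$ this does not change the image of $z_n$ in $X_U$. Put $\Lambda^w=\Lambda_{x_w}$. For real $w$, let $\Lambda^w$ be the set of non-cuspidal points of $X(\C_w)$.

In both cases $D_v^\ts$ acts continuously on $\Lambda^w$. The fibre $\Lambda_c^w$ over $c\in\Pi$ receives a proper surjection
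\begin{equation}\label{cover}
[B(w)^1]\to\Lambda^w_c .
\end{equation}
For finite $w$ this map is $h\mapsto\rho_{x_w}(h_fb)$, and for real $w$ it is $h\mapsto[h_w\sqrt{-1},h_fb]$, with a suitable base point $b$. It is $\SL_2(F_v)$-equivariant for a suitable identification $B(w)_v\cong M_2(F_v)$. Let $\nu^w_c$ be the image of Haar measure under \eqref{cover}. For $z\in H_nz_n$, the image of $\nu^w_{c(z)}$ at level $U$ is $\nu^w_z$.

Let $m_n$ be the $H_n$-invariant probability measure on $H_nz_n$, embedded diagonally in $\Pi\ts\prod_{w\in S_1}\Lambda^w$. This space is compact, unless $D=M_2(\Q)$ and $\infty\in S$.

In that exceptional case $H_n=\Gamma_{E_n}$, and the marginal of $m_n$ at $\infty$ comes from a full adelic torus orbit, which is invariant under the centre. We apply Duke's theorem in the form \cite[Theorem 4.6]{ELMV}: any limit of the measures on such orbits in the adelic quotient of ${\rm PGL}_2$, with discriminants tending to infinity, is a probability measure invariant under the adelic points of $\SL_2$. So $(m_n)$ is tight. Moreover, any limit of the marginals at $\infty$ has conditional measures $\nu_c^\infty$ over $\Pi$.

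In all cases we may therefore assume that $m_n$ tends to a probability measure $m$.

\emph{Step 3: unipotent invariance.} Choose $e_n\in\psi_n(E_{n,v})$ of trace zero with $e_n\in R_v-\varpi R_v$. We may assume that $e_n\to e\neq0$. The discriminant $-4\det e_n$ of $\OO_v[e_n]$ is divisible by $\varpi^{2s(z_n)}$. So the eigenvalues of $e_n$ tend to $0$, and $e$ is nilpotent.

Fix $a\in F_v$. For large $n$, the element $t_n=1+ae_n$ is a unit of $\psi_n(E_{n,v})$. If $v$ splits in $E_n$, divide $t_n$ by one of its eigenvalues, so that it is supported at the prime whose units correspond to the inertia group under (CM1). In either case $t_n\to1+ae$, and $t_n$ acts on $H_nz_n$ as an element of $H_n$. Thus $t_n$ preserves $m_n$. It follows that $m$ is invariant under $N=1+F_ve$.

\emph{Step 4: identification of the limit.} Disintegrate $m=\int_\Pi\delta_c\otimes m_c\,d\ov m(c)$. The group $N$ acts trivially on $\Pi$. So for almost all $c$, the measure $m_c$ is an $N$-invariant probability measure on $\prod_{w\in S_1}\Lambda_c^w$.

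The lifts of $m_c$ along the maps \eqref{cover} form a nonempty compact convex set. As $N$ is abelian, one of them is $N$-invariant. In the exceptional case of Step 2, the map \eqref{cover} at $\infty$ is the quotient by ${\rm SO}(2)$. Averaging the lift over ${\rm SO}(2)$ then makes its marginal on that factor equal to Haar measure. By Proposition \ref{rigid}, the lift is Haar measure. Hence $m_c=\bigotimes_{w\in S_1}\nu_c^w$.

Both averages in the theorem, evaluated on $\prod f_w$, therefore tend to
\[
\int_\Pi\ \prod_{w\in S_0}f_w(\zeta_{[x_w,c]})\prod_{w\in S_1}\nu_c^w(f_w)\ d\ov m(c).
\]
For the second average we use that the integrand is locally constant in $c$.
\end{proof}

\appendix
\section{Unipotent-invariant measures on quaternionic quotients}

We use the measure classification theorem of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}, in Tomanov's arithmetic form \cite[Theorem 2]{To}. Let $\mathbf G$ be a semisimple $\Q$-group, $S\ni\infty$ a finite set of places of $\Q$, and $\Theta\subset\mathbf G(\Q_S)$ an $S$-arithmetic lattice. Let $N\subset\mathbf G(\Q_S)$ be generated by one-parameter unipotent subgroups. Then every ergodic $N$-invariant probability measure on $\Theta\bks\mathbf G(\Q_S)$ is the homogeneous measure on a closed orbit $\Theta\bks\Theta Lg$. Here $L$ has finite index in $\mathbf L(\Q_S)$ for a $\Q$-subgroup $\mathbf L\subset\mathbf G$, and $gNg^{-1}\subset L$.

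The following consequence is close in spirit to the results of \cite{CV}.

\begin{prop}\label{rigid}
Let $B_1,\dots,B_k$ be pairwise non-isomorphic quaternion algebras over $F$, with identifications $B_{i,v}\cong M_2(F_v)$. Let $N\cong F_v$ be a maximal unipotent subgroup of $\SL_2(F_v)$, acting diagonally on $\prod_i[B_i^1]$. Let $m$ be an $N$-invariant probability measure on this product. Suppose that for each $i$, either $B_i$ is a division algebra, or $F=\Q$ and the $i$th marginal of $m$ is Haar measure. Then $m$ is Haar measure.
\end{prop}

\begin{proof}
By strong approximation and the Howe--Moore theorem, $N$ is mixing on each $[B_i^1]$ for Haar measure. So Haar measure is ergodic on each factor and on the product. In particular, almost all ergodic components of $m$ satisfy the hypothesis, and we may assume that $m$ is ergodic.

Let $\mathbf G=\prod_i{\rm Res}_{F/\Q}B_i^1$, and let $p$ be the prime below $v$. Let $S\supset\{p,\infty\}$ be a finite set of places of $\Q$. By strong approximation, the quotient of $\prod_i[B_i^1]$ by a compact open subgroup away from $S$ has the form $\Theta\bks\mathbf G(\Q_S)$. It suffices to show that the image $m_S$ of $m$ in every such quotient is Haar measure. Let $\mathbf L$, $L$ and $g$ be attached to $m_S$ as above.

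Let $\fl\subset\bigoplus_iB_i^0$ be the Lie algebra of $\mathbf L$, where $B_i^0$ denotes the elements of trace zero. Put
\[
\fl'=\{X\in\fl: FX\subset\fl\}.
\]
This is an $F$-Lie subalgebra, since $\alpha[X,X']=[\alpha X,X']$ for $\alpha\in F$. The Lie algebra of $gNg^{-1}$ is $F_v\cdot(e_1,\dots,e_k)$, where each $e_i\in B_{i,v}$ is nonzero and nilpotent. It is $F$-stable and lies in $\fl\otimes\Q_p$, so it lies in $\fl'\otimes\Q_p$.

We claim that $\fl'$ surjects onto each $B_i^0$. If $B_i$ is a division algebra, a proper $F$-subalgebra of $B_i^0$ has dimension at most one. Its completion at $v$ then contains no nonzero nilpotent element, which proves the claim in this case. Otherwise $F=\Q$ and $\fl'=\fl$. If the projection were not surjective, the $i$th marginal of $m_S$ would be carried by a Haar-null set, contrary to the hypothesis.

The $B_i^0$ are simple $F$-Lie algebras. They are pairwise non-isomorphic, because the Killing form of $B_i^0$ determines $B_i$. By Goursat's lemma, $\fl'=\bigoplus_iB_i^0$. Thus $\mathbf L=\mathbf G$, and $L$ is open in $\mathbf G(\Q_S)$. So $m_S$ is absolutely continuous with respect to Haar measure. Since Haar measure is ergodic, the two are equal.
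\end{proof}

\end{document}
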